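\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SA}{\mathcal{S}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
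\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Amplified endomorphisms of normal varieties and Fano type bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex normal projective variety with a non-isomorphic polarized endomorphism or, more generally, an int-amplified endomorphism. We show that $X$ has a finite covering, \'etale in codimension one, for which the normalized graph of the Albanese map is a Zariski locally trivial bundle. The structure group is an algebraic torus and the fiber is of Fano type. Nothing is assumed about the singularities of $X$.
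\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\CC$ unless another field is named. A surjective endomorphism $f$ of a normal projective variety $X$ is \emph{polarized} if $f^*H\sim qH$ for an ample divisor $H$. It is \emph{int-amplified} if $f^*H-H$ is ample for an ample divisor $H$. A non-isomorphic polarized endomorphism is int-amplified.

Nakayama and Zhang \cite{NZ} described the varieties with a non-isomorphic polarized endomorphism, up to a conjecture which was later proved in \cite{GKP}. After a covering \'etale in codimension one and a birational modification, such a variety is a flat family of normal rationally connected varieties over an abelian variety. Meng \cite{Me} constructed this fibration for int-amplified endomorphisms.

Finer results in the literature restrict the singularities or the endomorphism. If $X$ is $\QQ$-factorial and klt, then a covering is of Fano type over its Albanese variety, by Yoshikawa \cite{Yo21}. For klt K\"ahler varieties a flat fibration is obtained in \cite{MaZ}. Toric structures have been found when the ramification is totally invariant (\cite{MYY}, \cite{MeZ}) and when $f$ is Galois (\cite{JL}). Projective bundles are studied in \cite{Am}.

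We prove that the fibration is a fiber bundle with a torus as structure group, for every normal $X$ and every int-amplified $f$. As in \cite{NZ}, let $q^\natural(X)$ be the supremum of the irregularities of smooth models of the finite coverings of $X$ \'etale in codimension one.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety admitting an int-amplified endomorphism. Then there exist a finite Galois covering $\tau\colon V\to X$ \'etale in codimension one, a birational morphism $\rho\colon Z\to V$, and a morphism $\varpi\colon Z\to A$ onto an abelian variety, with the following properties.
\begin{enumerate}
\item The map $\varpi\circ\rho^{-1}$ is the Albanese map of $V$, the variety $Z$ is the normalization of its graph, and $\dim A=q^\natural(X)$.
\item We have $Z\simeq P\times^TF$ over $A$, for an algebraic torus $T$, a $T$-torsor $P\to A$, and a normal projective $T$-variety $F$. In particular, $\varpi$ is Zariski locally trivial.
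\item The fiber $F$ is of Fano type and $F_{\reg}$ is simply connected.
\item Every surjective endomorphism $f$ of $X$ fits in a commutative diagram
\[\begin{CD}
A@<{\varpi}<<Z@>{\rho}>>V@>{\tau}>>X\\
@V{f_A}VV@V{f_Z}VV@V{f_V}VV@V{f}VV\\
A@<{\varpi}<<Z@>{\rho}>>V@>{\tau}>>X.
\end{CD}\]
If $f$ is int-amplified or polarized, then so are $f_V$, $f_Z$ and $f_A$.
\end{enumerate}
\end{theorem}

The fibration in Theorem~1.1 of \cite{NZ} need not be locally trivial (Example~\ref{ex}), so the choice of $\tau$ matters. If $X$ is of klt type, then $V$ has rational singularities and $\rho$ is an isomorphism.

We do not determine the fiber. What is expected is the following form of a well-known conjecture (cf.\ \cite{Yo21}, \cite{MYY}, \cite{JL}).

\begin{conjecture}
The variety $F$ in Theorem~\ref{main} is toric.
\end{conjecture}

The next result does not depend on the conjecture. It strengthens Theorem~1.3 of \cite{NZ}. For klt varieties, (1) is contained in \cite{Yo21} and \cite{MaZ}.

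\begin{theorem}\label{second}
Let $X$ be a normal projective variety of dimension $n$ admitting an int-amplified endomorphism.
\begin{enumerate}
\item The following are equivalent: $q^\natural(X)=0$; $X$ is of Fano type; $\pi_1(X_{\reg})$ is finite.
\item The group $\pi_1(X_{\reg})$ has a subgroup of finite index which is nilpotent of class at most two.
\item If $q^\natural(X)=n-1$, then $Z\simeq\PP_A(\SO\oplus L)$ for a line bundle $L$.
\end{enumerate}
\end{theorem}

The proof uses a splitting property of the trace maps of the iterates of $f$. It is modelled on global $F$-regularity \cite{SS}; trace maps of endomorphisms are also central in \cite{KT}. Section~3 establishes this property over an abelian variety. The induction there follows the plan of \cite{MZ18} and \cite{Yo21}, but the minimal model program on $X$ is not assumed to be equivariant. In Section~4 the traces give local triviality, and then a connection on the universal vector extension of $A$, from which the torus is obtained.

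\subsection*{Notation and Conventions}
We follow \cite{Ko} for singularities of pairs, and write $a_B(v)$ for the log discrepancy of a divisorial valuation $v$ with respect to $(X,B)$. A pair $(X,\Delta)$ is of \emph{Fano type} if $(X,B)$ is klt and $-(K_X+B)$ is ample for some $B\ge\Delta$. A finite covering \'etale in codimension one is called \emph{quasi-\'etale}, and $\Ram(f)$ is the ramification divisor. The Albanese map of $X$ is that of a smooth model. Graphs are always normalized. The bundle $P\times^TF$ is $(P\times F)/T$.

A \emph{system} is a normal projective variety with an int-amplified endomorphism; a point is allowed. We usually write $f$ for the endomorphism of any system, and $d=\deg f$. A \emph{fibration} is a dominant rational map $X\dashrightarrow Y$ with $\CC(Y)$ algebraically closed in $\CC(X)$. A prime divisor is \emph{horizontal} over a subfield $\KK\subset\CC(X)$ if its valuation is trivial on $\KK$, and \emph{vertical} otherwise. The subfield is \emph{stable} if $f^*\KK\subset\KK$. For a valuation $v$ we put $f_*v=v\circ f^*$ and call $v$ a \emph{preimage} of $f_*v$.

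\section{Some preliminary properties}

We use the following known results.
\begin{enumerate}
\item[(F1)] (\cite{Me}) An endomorphism is int-amplified if and only if all its eigenvalues on $N^1$ have modulus $>1$. This property descends along equivariant dominant rational maps and ascends along generically finite ones. The same holds for being polarized (\cite{MZ18}).
\item[(F2)] (\cite{Me}; \cite{NZ} and \cite{GKP} in the polarized case) A system has a quasi-\'etale covering with a fibration onto an abelian variety whose general fiber is rationally connected. Consequently the Albanese map of a system is an equivariant fibration.
\item[(F3)] (\cite{Me}) An int-amplified endomorphism $g$ of an abelian variety has a fixed point, and its eigenvalues on $H^1$ have modulus $>1$. A proper closed subset $\Sigma$ with $g^{-1}(\Sigma)\subset\Sigma$ is empty.
\item[(F4)] (Chow reduction, \cite{MZ22}, Section~7) A stable subfield which is algebraically closed in $\CC(X)$ is the function field of a system $Y$. The graph of $X\dashrightarrow Y$ is again a system.
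\item[(F5)] (\cite{Br}) Let $\Delta$ have coefficients of the form $1-1/m$. The orbifold fundamental group of $(X_{\reg},\Delta)$ is finite if $(X,\Delta)$ is a klt germ or a projective pair of Fano type.
\end{enumerate}

\begin{lemma}\label{lift}
Let $U\subset X_{\reg}$ be open and dense. Let $X'\to X$ be the Galois covering given by the intersection of all subgroups of $\pi_1(U)$ of index at most $N$. Every surjective endomorphism $f$ of $X$ with $f^{-1}(U)=U$ in codimension one lifts to $X'$. The lift can be chosen compatibly with a given lift to an intermediate covering.
\end{lemma}

\begin{proof}
Removing a subset of codimension two does not change $\pi_1(U)$, so $f$ induces an endomorphism of this finitely generated group. Every endomorphism preserves the intersection. For the last assertion, extend the given endomorphism of the intermediate field to an embedding of $\CC(X')$ into an algebraic closure. It differs from a lift by an element of the Galois group.
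\end{proof}

Every finite covering of $X$ \'etale over $U$ is dominated by such an $X'$ (cf.\ the lifting theorem in \cite{MaZ}).

\begin{lemma}\label{class}
Let $X$ be a system. For every effective divisor $D$, the degree of $f^k_*D/d^k$ tends to zero. Suppose that the Albanese map $\alpha$ is a morphism. Then $N(X):=\Cl(X)/\alpha^*\Pic^0(\Alb X)$ is finitely generated, $f^*$ is bijective on $\Cl(X)_\QQ$, and $(f^*)^{-k}=f^k_*/d^k$ tends to zero on $N(X)_\RR$.
\end{lemma}

\begin{proof}
The first assertion follows from (F1), since $D$ is bounded by a Cartier divisor. The group $N(X)$ is a quotient of the N\'eron--Severi group of a resolution. We have $f_*f^*=d$, and $f^*$ is an isogeny of $\Pic^0(\Alb X)$; this gives bijectivity. Finally, let $H$ be very ample. An effective divisor of degree $\delta$ is contained in a member of $|\delta H|$, so its class has norm $O(\delta)$.
\end{proof}

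A prime divisor on or over $X$ is \emph{special} if it has only finitely many iterated preimages. These are then permuted by $f$. Every member of a finite set of prime divisors closed under taking preimages is special.

\begin{lemma}\label{special}
Let $\pi\colon X\dashrightarrow Y$ be an equivariant dominant rational map of systems.
\begin{enumerate}
\item There are finitely many special prime divisors $E$ on $X$, and each satisfies $f^{k*}E=eE$ for some $k$ and some $e>1$. A prime divisor whose image in $Y$ has codimension at least two is special.
\item If $\pi$ is a fibration, then $E\mapsto\pi(E)$ is a bijection from the non-special vertical prime divisors of $X$ to the non-special prime divisors of $Y$. If moreover $Y$ is abelian, then all special divisors are horizontal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma~\ref{class} gives $e>1$. So every cycle of special divisors contains a component of $\Ram(f)$. The divisors in the last assertion form a finite set closed under preimages.

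(2) The fields $f^*\CC(X)$ and $\CC(Y)$ are linearly disjoint over $f^*\CC(Y)$. Hence every preimage of $v|_{\CC(Y)}$ is the restriction of a preimage of $v$. Thus the restriction of a special divisor has finitely many iterated preimages, and by (F3) it is trivial if $Y$ is abelian. For the same reason, the finitely many prime divisors of $Y$ dominated by two or more prime divisors of the graph of $\pi$ form a set closed under preimages. So they are special. Finally, the divisors dominating a special divisor are special.
\end{proof}

\begin{dfn}
An \emph{orbifold system} is a system with integers $m_E\ge1$ attached to its prime divisors, almost all equal to $1$, such that $m_{f(E)}$ divides $e_Em_E$. Here $e_E$ is the ramification index of $f$ along $E$. We put
\[\Delta=\sum(1-1/m_E)E,\qquad R_k=\Ram(f^k)+\Delta-f^{k*}\Delta,\qquad R=R_1.\]
\end{dfn}

The coefficient of $R$ along $E$ is $e_E/m_{f(E)}-1/m_E\ge0$. We have $R_{k+l}=R_k+f^{k*}R_l$ and $R\sim K_X+\Delta-f^*(K_X+\Delta)$. The multiplicities of the special divisors may be replaced by any common value.

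An equivariant generically finite map of systems $\tau\colon X'\dashrightarrow X$ is \emph{admissible} if its ramification index $e$ along each non-special $E'$ divides $m_{\tau(E')}$. We then put $m_{E'}=m_{\tau(E')}/e$. For an equivariant fibration $\pi\colon X\dashrightarrow Y$ and a non-special divisor $D=\pi(E)$, we put $m_D=m_E\ord_E(\pi^*D)$. In both cases special divisors get multiplicity one. By multiplicativity of ramification indices, $X'$ and $Y$ are orbifold systems, and
\begin{equation}\label{pull}
R_k^{X'}=\tau^*R_k^X,\qquad R_k^X=\pi^*R_k^Y.
\end{equation}
The first equality holds along non-special divisors, and the second along non-special vertical divisors.

Let $\Tr_k\colon\CC(X)\to\CC(X)$ be the trace of $f^k$. We have $w(\Tr_kb)\ge\min v(b)$, where $v$ runs over the preimages of $w$ under $f^k$. A coefficient of $R_k$ is smaller than the corresponding ramification index. Therefore
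\begin{equation}\label{trace}
\dv b+R_k\ge0\text{ over }E\quad\Longrightarrow\quad\ord_E\Tr_k(b)\ge0.
\end{equation}

\begin{dfn}
An orbifold system $X$ is \emph{regular} over a stable subfield $\KK$ if, for every effective divisor $D$, there exist $k\ge1$ and $b\in\CC(X)$ such that $\Tr_k(b)=1$ and
\[\dv b+R_k\ge D\]
along all non-special horizontal prime divisors. If $\KK=\CC(Y)$, we also say that $X$ is regular over $Y$.
\end{dfn}

\begin{remark}\label{large}
After dividing $b$ by a power of $d$, we may increase $k$. So regularity is not affected by iterating $f$. The coefficients of $R_k$ along special divisors tend to infinity. Hence the inequality can also be achieved along the special divisors of any given system birational to $X$.
\end{remark}

\begin{lemma}\label{cover}
Let $\tau\colon X'\dashrightarrow X$ be admissible and let $\KK\subset\CC(X)$ be stable. Then $X$ is regular over $\KK$ if and only if $X'$ is.
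\end{lemma}

\begin{proof}
If $b'$ works for $\tau^*D$, then $\Tr_\tau(b')/\deg\tau$ works for $D$, by \eqref{pull}.

Conversely, by (F4) we may assume that $X'$ has a morphism to a model of the algebraic closure $\KK'$ of $\KK$ in $\CC(X')$. Let $b$ work for $D$, with $k$ large, and let $t$ be the trace of $\tau^*b$ under the $k$-th iterate on $X'$. By \eqref{trace}, $t$ has no horizontal poles, so $t\in\KK'$. It is non-zero, since $\Tr_\tau(t)=\deg\tau$. Thus $\tau^*b/f^{k*}t$ works for $\tau^*D$.
\end{proof}

\begin{lemma}\label{glue}
Let $\pi\colon X\dashrightarrow Y$ be an equivariant fibration, and give $Y$ the multiplicities defined above. If $X$ is regular over $Y$ and $Y$ is regular over $\KK$, then $X$ is regular over $\KK$.
\end{lemma}

\begin{proof}
Given $D$, choose $k$ and $b$ for $X$ over $Y$. The inequality then fails along only finitely many non-special divisors, and each of them dominates a non-special divisor of $Y$. Choose $l$ and $b'$ on $Y$ for a divisor containing the $f^k$-images of these with large coefficients. By \eqref{pull}, the function $b\cdot f^{k*}\pi^*b'$ satisfies the inequality for $R_{k+l}$. Its trace is $\Tr_l(\pi^*b')$, a non-zero constant.
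\end{proof}

\begin{lemma}\label{FT}
Let $X\to Y$ be an equivariant fibration which is a morphism. If $X$ is regular over $Y$, then $(F,\Delta|_F)$ is of Fano type for a general fiber $F$.
\end{lemma}

\begin{proof}
For a rational $m$-canonical form $\omega$, let $a_\omega$ be the log discrepancy with respect to $-\frac1m\dv\omega$. Choose $\omega$ with $a_\omega>0$ on all divisorial valuations, for example by pulling back such a form from $(\PP^1)^{\dim X}$. Let $H$ be an effective ample divisor. By Remark~\ref{large} there are $k$ and $b$ with $\Tr_k(b)=1$ and
\[\dv b+R_k\ge\Delta+\tfrac1m\dv\omega+H\]
along all horizontal divisors.

Let $\omega_0$ be a rational top form and $K_X=\dv\omega_0$. Put $s=b^m(f^{k*}\omega_0)^m/\omega\in\CC(X)$. Along horizontal divisors,
\[\dv s\ge mH+mf^{k*}(K_X+\Delta).\]
So $-(K_X+\Delta)$ is big on $F$. Moreover, the coefficients $s_i$ of the characteristic polynomial of $s$ for $f^k$ satisfy $\dv s_i\ge im(K_X+\Delta)$ along horizontal divisors.

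Put $\omega_i=\omega_0^{im}/s_i$ for $s_i\ne0$. Let $w$ be a divisorial valuation, and let $v$ run over its preimages under $f^k$. Since $\min_iw(s_i)/i=\min_vv(s)$, we get
\[\max_ia_{\omega_i}(w)=\max_v\,(a_\omega(v)-v(b)).\]
This is positive, because $\Tr_k(b)=1$ forces $v(b)\le0$ for some $v$. Take $N$ large and divisible. By Bertini's theorem on a log resolution, a general linear combination of the $s_i^{N/i}$ gives a klt pair $(F,\Theta)$ with $K_F+\Theta\sim_\QQ0$ and $\Theta\ge\Delta|_F$. As $\Theta-\Delta|_F$ is big, the assertion follows.
\end{proof}

\section{The reduction to a regular fibration}

In this section $f$ is freely replaced by an iterate. Our aim is:

\begin{theorem}\label{reduce}
For every orbifold system $X$ there exist an admissible map $X'\dashrightarrow X$ and an equivariant fibration $X'\dashrightarrow A$ onto an abelian variety such that $X'$ is regular over $A$.
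\end{theorem}

We need the cone and contraction theorems for lc pairs \cite{Fu} and the following results. They apply over function fields by spreading out.
\begin{enumerate}
\item[(M1)] (\cite{HX}, Theorem~1.1) A dlt pair projective over $U$ has a good minimal model over $U$ if it has one over an open subset which meets the images of all its lc centers.
\item[(M2)] (\cite{Bi12}, Theorem~1.1) Suppose that $(X,B+E)$ is lc and projective over $U$, that $E\ge0$ is $\QQ$-Cartier, and that $K_X+B+E\sim_{\QQ,U}0$. Then $(X,B)$ has a good minimal model or a Mori fiber space over $U$.
\item[(M3)] (\cite{HH}, Theorem~1.7) For an lc pair, not necessarily $\QQ$-factorial, whose log canonical divisor is not pseudo-effective, some minimal model program ends with a Mori fiber space.
\end{enumerate}

\begin{dfn}
A \emph{Fano model} of $X$ consists of a stable subfield $\KK$, algebraically closed in $\CC(X)$, and a normal projective $\KK$-variety $X'$ of positive dimension with function field $\CC(X)$, such that:
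\begin{itemize}
\item $f$ induces a finite morphism $X'\to X'$;
\item the non-special prime divisors of $X'$ are the non-special horizontal prime divisors of $X$;
\item $(X',\Delta)$ is lc, $-(K_{X'}+\Delta)$ is ample, and $f^*(K_{X'}+\Delta)\sim_\QQ q(K_{X'}+\Delta)$ for an integer $q>1$.
\end{itemize}
\end{dfn}

\begin{proposition}\label{model}
If $R\ne0$, then $X$ has a Fano model.
\end{proposition}

\begin{proof}
Replace $X$ by the graph of its Albanese map. Put $B_i=f^i_*R/d^i$. The series $\sum B_i$ is used in \cite{Yo26} when $K_X+\Delta$ is $\QQ$-Cartier. By Lemma~\ref{class},
\begin{equation}\label{series}
K_X+\Delta+\textstyle\sum_{i\ge1}B_i=0\quad\text{in }N(X)_\RR.
\end{equation}
Let $\Lambda\subset N(X)_\QQ$ be the span of the $B_i$. It is $f^*$-stable and contains $K_X+\Delta$. Choose $N$ such that $B_1,\dots,B_N$ span $\Lambda$, and put $\Gamma=\frac12(B_1+\dots+B_N)$.

\smallskip
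\emph{Step}~1. \emph{There is a small projective modification $X_1\to X$ on which all classes in $\Lambda$ are $\QQ$-Cartier and $(X_1,\Delta+\Gamma)$ is lc. It is an isomorphism over the open set $X^\Lambda$ where these classes are already $\QQ$-Cartier, and no lc center maps into $\Supp\Gamma$.}

Choose $\Theta_0$, not necessarily effective, such that $K_X+\Delta+\Theta_0$ is $\QQ$-Cartier and $a_{\Delta+\Theta_0}\ge0$. Put
\[\Theta_k=f_*(\Theta_{k-1}+R)/d=B_1+\dots+B_k+f^k_*\Theta_0/d^k.\]
Then $K_X+\Delta+\Theta_k\sim_\QQ f_*(K_X+\Delta+\Theta_{k-1})/d$ is $\QQ$-Cartier, being a norm. Norms commute with birational base change. Hence $a_{\Delta+\Theta_k}(w)$ is a weighted average of $a_{\Delta+\Theta_{k-1}}$ over the preimages of $w$, and is non-negative. Choose an effective Cartier divisor $L\ge-\Theta_0$ and put $L_k=f^k_*L/d^k$. By Lemma~\ref{class}, $v(L_k)\to0$ for each divisorial valuation $v$.

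Let $\omega$ be a section of $m(K_X+\Delta+\Gamma)$ near the generic point of the center of $v$, with zero divisor $mG$. The divisor $D_k=\Theta_k+L_k-\Gamma+G$ is $\QQ$-Cartier, and $D_k\ge\Gamma$ for $k\ge N$. We have
\[a_\omega(v)=a_{\Delta+\Theta_k}(v)+v(D_k)-v(L_k).\]
Hence $a_\omega(v)\ge c_v$, where $c_v\ge0$ is the infimum of $v(D)$ over the local $\QQ$-Cartier divisors $D\ge\Gamma$. In particular $(X^\Lambda,\Delta)$ is lc.

If the center of $v$ lies in a component $E$ of $\Gamma$, then $c_v>0$. Indeed, some divisorial valuation with the same center dominates $\ord_E$, and any two such valuations are linearly comparable by Izumi's theorem \cite{Re}.

Take a log resolution $\widetilde X\to X$ on which the inverse image of $\Supp\Gamma$ is part of the normal crossing divisor. Add the exceptional divisors to the transform of $\Delta+\Gamma$, with coefficient $1-\varepsilon$ for those over $\Supp\Gamma$ and $1$ for the others. For small $\varepsilon$, the estimate above shows that the relative log canonical algebra of this dlt pair is $\bigoplus_m\SO_X(m(K_X+\Delta+\Gamma))$, in divisible degrees. No lc center lies over $\Supp\Gamma$. Over $X\setminus\Supp\Gamma\subset X^\Lambda$, a dlt modification is a good minimal model. By (M1) the algebra is finitely generated. Its Proj is a small lc model of $(X,\Delta+\Gamma)$ with no lc center over $\Supp\Gamma$.

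On this model, apply the construction again to $\Gamma-\frac14B_1$, using the lower bound $a_{\Delta+\Gamma}(v)$ in place of $c_v$. This makes $B_1$ $\QQ$-Cartier. Repeating it for $B_2,\dots,B_N$ gives $X_1$.

\smallskip
By \eqref{series}, $K_{X_1}+\Delta+\Gamma$ is not pseudo-effective. So (M3) gives a birational contraction $X\dashrightarrow X_2$ and a Mori fiber space $X_2\to Y$ over $\Alb X$. The classes in $\Lambda$ remain $\QQ$-Cartier, by the contraction theorem. Let $X'$ be the generic fiber and $\KK_0=\CC(Y)$. Then $\Lambda$ spans a line in $\Pic(X')_\QQ$. Thus $(X',\Delta)$ is lc and $-(K_{X'}+\Delta)$ is ample.

The map $X\dashrightarrow X_2$ is an isomorphism at the generic point of each lc center $W$ of $(X',\Delta)$. It identifies $W$ with an lc center of $(X^\Lambda,\Delta)$. We have $f^{-1}(X^\Lambda)\subset X^\Lambda$, and over $X^\Lambda$
\begin{equation}\label{disc}
a_\Delta(f_*v)=a_\Delta(v)+v(R).
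\end{equation}
So each of the finitely many lc centers of $(X^\Lambda,\Delta)$ is the image of an lc center. Hence $f$ permutes them, and we may assume $f(W)=W$.

\smallskip
\emph{Step}~2. \emph{The field $\KK_0$ is stable under an iterate of $f$.}

Let $D$ be the transform on $X$ of a general very ample divisor of $Y$. Let $\KK_j$ be the algebraic closure in $\CC(X)$ of the field of ratios of sections of multiples of $f^j_*D$. For $j=0$ this is $\CC(Y)$. Since $f^*f_*^{j+1}D\sim_\QQ d\,f^j_*D$, the field $\KK_j$ is the algebraic closure of $f^*\KK_{j+1}$ in $\CC(X)$. It follows that
\[\CC(\Alb X)\subset\KK_j\subset\SO_{X,W}\]
for every $j$ and every $W$ as above, since this holds for $j=0$.

Let $\eta_j$ be the wedge product of the differentials of a transcendence basis of $\KK_j$. Its divisor of zeros and poles is vertical over $\KK_j$. Let $c_j\in N(X)$ be the class of this divisor. The cokernel of an exterior power of $df$ is killed by the Jacobian. So $c_j=f^*c_{j+1}+G_j$ with $0\le G_j\le\Ram(f)$. By Lemma~\ref{class} the $c_j$ are bounded. Thus $c_k=c_l$ for some $k<l$.

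Consequently there is $u\in\CC(X)$ such that $\dv\eta_l-\dv\eta_k-\dv u$ comes from $\Alb X$. The form $\eta_l/u$ has no pole horizontal over $\KK_k$. A prime divisor containing $W$ is horizontal over both $\KK_k$ and $\KK_l$, so $u$ is a unit of $\SO_{X,W}$. Lemma~\ref{lcfano}(1) below now applies to $f^{k*}(\eta_l/u)$ and shows that it is proportional to $\eta_0$. It is also proportional to $\eta_{l-k}$. Therefore $\KK_{l-k}=\KK_0$.

\smallskip
\emph{Step}~3. \emph{The variety $X'$ is a Fano model.}

Let $E$ be a prime divisor contracted by $X\dashrightarrow X_2$. It is the only effective $\QQ$-divisor in its $\QQ$-linear class. So $f^{k*}f^k_*E=d^kE$, and $f^{k*}(f^k(E))=e_kE$ for some $e_k$. Lemma~\ref{class} gives $e_k\to\infty$. Thus $f^i(E)$ is a component of $\Ram(f)$ for infinitely many $i$. Hence $E$ is special.

It follows that $\Cl(X')$ is an equivariant quotient of $N(X)$. So $f^*$ acts on the line spanned by $\Lambda$ as an integer $q>1$. Characteristic polynomials show that the induced endomorphism of the section ring of $-(K_{X'}+\Delta)$ is integral. Hence $f$ is a finite morphism on $X'$.
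\end{proof}

The following lemma was used in Step~2, and is needed again in the next proposition.

\begin{lemma}\label{lcfano}
Let $(X',\Delta)$ be a geometrically irreducible projective lc pair over a function field $\KK$, with $-(K_{X'}+\Delta)$ ample.
\begin{enumerate}
\item Let $\eta$ be a rational $p$-form of $X'$ over $\CC$. Suppose that it is regular in codimension one and is a K\"ahler differential at the generic point of each lc center. Then $\eta\in\Omega^p_{\KK/\CC}\otimes\KK(X')$.
\item If the pair is not klt, then the dual complex of its lc places is $\QQ$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over $\overline\KK\simeq\CC$ and take a $\QQ$-factorial dlt modification. Let $S$ be the whole modification or one of its strata. Let $\Delta_S$ be the different, $E_S=\lfloor\Delta_S\rfloor$, and $\pi\colon S\to W$ the map onto the image in $X'$. Then $(S,\{\Delta_S\})$ is klt, and $-E_S-K_S-\{\Delta_S\}$ is the pullback of an ample divisor. By Koll\'ar's theorems (\cite{Fu}, Theorem~6.3), the sheaves $R^j\pi_*\SO(-E_S)$ are torsion free and have no higher cohomology. So the restriction
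\begin{equation}\label{inj}
H^j(S,\SO(-E_S))\longrightarrow H^j(G,\SO(-E_S|_G))
\end{equation}
to a general fiber $G$ of $\pi$ is injective. We pass to a log resolution which is an isomorphism at the generic points of all strata, keeping the notation. The groups do not change (\cite{Ko}, Theorem~2.87), and the left one is $\operatorname{Gr}_F^0H^j_c(S\setminus E_S)$.

(2) For the whole variety $G$ is a point. So $\operatorname{Gr}^0_FH^j_c$ vanishes for $j>0$, and hence so does the weight zero part of $H^j_c$. This part is the reduced cohomology of the dual complex in degree $j-1$. The complex over $\KK$ is a quotient of that over $\overline\KK$ by a finite group.

(1) Filter the $p$-forms by the number of factors from $\Omega^1_{\KK/\CC}$. If the assertion fails, the leading term of $\eta$ has a coefficient which is a non-zero relative $j$-form $\omega$ with $j>0$. It is regular in codimension one on the dlt modification. By \cite{GKKP} it is holomorphic on the resolution. Its restriction to a stratum $S$ comes from $W$, so it vanishes on $G$.

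We show that $\omega|_S=0$ by induction on $\dim S$. By the induction hypothesis $\omega|_S$ vanishes on $E_S$, so it defines a class in $H^j_c(S\setminus E_S)$. The image of the conjugate class in $\operatorname{Gr}^0_F$ is zero by \eqref{inj}. Its further image in $H^j(S,\SO_S)$ is the conjugate of $\omega|_S$. Thus $\omega|_S=0$. For the whole variety this is a contradiction.
\end{proof}

We next remove the lc centers. Eigenvaluations are extracted equivariantly in \cite{LM} and \cite{Yo26}. The use of a non-expanding metric on valuations goes back to \cite{GR}.

\begin{proposition}\label{klt}
If $X$ has a Fano model, then it has a klt Fano model.
\end{proposition}

\begin{proof}
Let $X'/\KK$ be a Fano model which is not klt. It suffices to find another with fewer lc centers. Let $H$ be a multiple of $-(K_{X'}+\Delta)$ with $f^*H\sim qH$ whose section ring is generated in degree one. Let $\Sigma$ be the cone over the dual complex, regarded as a space of quasi-monomial valuations trivial on $\KK$. By \eqref{disc}, preimages of lc places are lc places, $f$ permutes the lc centers, and $R$ contains none of them. So $\Phi=f_*/q$ maps $\Sigma$ to itself. It is rational and piecewise linear, since so is $v\mapsto v(\mathfrak a)$ for every ideal $\mathfrak a$.

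\smallskip
\emph{Step}~1. \emph{The map $\Phi$ is an isometry for the metric}
\[\delta(v,w)=\sup\{|v(D)-w(D)|:0\le D\sim_\QQ H\}.\]

We first check that $\delta$ is finite and continuous. Fix a cone of $\Sigma$. Take local equations of the divisors defining it, and add units whose residues form a transcendence basis of the stratum. This gives a transcendence basis $z$ over $\KK$ in which the valuations of the cone are monomial. Let $s_0\in H^0(H)$ be non-zero at the center of the cone. There is $p\in\KK[z]$ such that, for all $s\in H^0(mH)$, the characteristic polynomial of $p^ms/s_0^m$ has coefficients in $\KK[z]$ of degree $O(m)$. By the Newton polygon, $v\mapsto v(s/s_0^m)$ is piecewise linear with slopes $O(m)$. This proves the claim. In particular, the balls $\Sigma_r=\{v:\delta(v,0)\le r\}$ are compact.

Clearly $\Phi$ does not increase $\delta$. Choose $0\le L\sim_\QQ H$ containing all lc centers. By compactness, $\delta(v,0)\le Cv(L)$ on $\Sigma$ for some $C$. Let $w\in\Sigma_1$ be divisorial. The number $w(f^k_*L/d^k)$ is at most $q^{-k}$, and it is a weighted average of $v(L)$ over the preimages $v$ of $w$ under $f^k$. Hence $\Phi^k(\Sigma_C)\supset\Sigma_1$.

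So the compact set $\bigcap_k\Phi^k(\Sigma_C)$ contains $\Sigma_1$, and $\Phi$ maps it onto itself. A surjective non-expanding self-map of a compact metric space is an isometry. The assertion follows by homogeneity.

\smallskip
\emph{Step}~2. \emph{Extraction of a special divisor.}

By Lemma~\ref{lcfano}(2) and the Lefschetz fixed point theorem, $\Phi$ preserves a ray. By Step~1 it fixes the ray pointwise. The fixed locus is a rational polyhedral set, so it contains some $\ord_E$. Since $\Phi$ is injective, $E$ is its own unique preimage.

Apply (M2) to a dlt modification containing $E$. We get a birational morphism $\pi\colon X''\to X'$ whose only exceptional divisor is $E$, with $-E$ relatively ample. These properties determine $X''$, and they also hold for its normalized base change by $f$. So $f$ is a finite morphism on $X''$, and it multiplies the ample class $\pi^*H-\varepsilon E$ by $q$. We have
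\[K_{X''}+\Delta=\pi^*(K_{X'}+\Delta)-E.\]
This divisor is not pseudo-effective. The pair $(X'',\Delta)$ is lc and has fewer lc centers than $(X',\Delta)$.

\smallskip
\emph{Step}~3. \emph{A new Fano model.}

Run the program (M3) on $(X'',\Delta)$. The operator $f^*/q$ preserves the nef cone and fixes an ample class, so it generates a relatively compact group. Hence every extremal ray is recurrent. Negative extremal rays are isolated, so they are periodic. After iteration each contraction is therefore equivariant. So is the corresponding relative ample model, since the relative Picard number is one. The same reasoning applies at each step.

The contracted divisors are special, and the number of lc centers does not increase. The generic fiber of the resulting Mori fiber space is the required Fano model.
\end{proof}

\begin{proposition}\label{regular}
If $X$ has a klt Fano model $X'/\KK$, then $X$ is regular over $\KK$.
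\end{proposition}

\begin{proof}
Put $L=-(K_{X'}+\Delta)$, and choose a very ample $H=rL$ with $f^*H\sim qH$. Let $S$ be its section ring and $\varphi$ the induced finite endomorphism of $S$. We pull divisors of $X'$ back to the cone $\operatorname{Spec}S$. Fix a non-zero homogeneous $c\in S$. Let $\mathfrak a$ be generated by all $\Tr_{\varphi^k}(b)$ with $k\ge1$, $b\in\operatorname{Frac}S$ and $\dv b+R_k\ge\dv c$. By \eqref{trace} it is a non-zero homogeneous ideal of $S$.

It suffices to show $\mathfrak a=S$. Indeed, some $b$ of degree zero then has trace in $\KK^\times$, and can be normalized to have trace one. From $R_{k+l}=R_k+f^{k*}R_l$ we get
\begin{equation}\label{compat}
h\in S,\quad\dv h\le R_l\quad\Longrightarrow\quad\Tr_{\varphi^l}(h^{-1}\mathfrak a)\subset\mathfrak a.
\end{equation}
So it is enough to find such an $h$ in $\mathfrak a$.

Take $h=1$ in \eqref{compat} and complete at a closed point. The local traces of $1$ are the non-zero local degrees. Hence the zero set of $\mathfrak a$ contains its inverse image under $\varphi$. Each of its components is therefore the vertex, or the cone over a proper subvariety $W\subset X'$ with $f^{-j}(W)=W$ for some $j$.

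We claim that $W\subset\Supp R_j$. Otherwise, spread out over $\CC$ and take a very general point of $W$. There $f^{jk}$ is a finite map of klt orbifold germs, \'etale in codimension one in the orbifold sense. By the projection formula its degree is $q^{jk\operatorname{codim}W}$. But the group in (F5) is finite, and its order is the same at all general points of $W$. This is a contradiction for large $k$.

Consider the group of $\QQ$-divisors whose coefficient along each $E$ lies in $\frac1{m_E}\ZZ$, modulo principal divisors and $\ZZ H$. It is finitely generated, and $f^*$ acts on it. The classes $f^{i*}L$ are killed by $r$, so they form an eventually periodic sequence. Thus for some $i$ and every sufficiently divisible $j$, we have $f^{i*}R_j=\dv h_0$ with $h_0\in S$ of positive degree. By the claim, all $\varphi^{lj}(h_0)$ lie in $\sqrt{\mathfrak a}$. For large $N$ the product $h=\prod_{l<N}\varphi^{lj}(h_0)$ lies in $\mathfrak a$, and $\dv h\le R_{i+Nj}$.
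\end{proof}

\begin{proposition}\label{etale}
If $R=0$, then there is an admissible map $Z\dashrightarrow X$ such that either $R^Z\ne0$ or $Z$ is an abelian variety.
\end{proposition}

\begin{proof}
Assume that $R^Z=0$ for every admissible $Z\dashrightarrow X$. We may assume that the Albanese map is a morphism. By Lemma~\ref{class} and (F3), $f^*-1$ is injective on $\Cl(X)_\QQ$. So $K_X+\Delta\sim_\QQ0$. The index-one covering is admissible, because $f^*$ multiplies the defining pluricanonical form by a constant. Hence we may assume $\Delta=0$.

By (F2) and Lemma~\ref{lift} there is an equivariant quasi-\'etale covering whose Albanese variety $A$ has the largest possible dimension. Let $Z\to A$ be the graph of its Albanese map. It has no special divisors, so it is small over the covering. Let $F$ be a very general fiber. By (F2) and maximality, the components over $F$ of any quasi-\'etale covering of $Z$ are rationally connected.

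Suppose that $\dim F>0$. Then $f$ has degree $e>1$ on fibers. Put $\Pi=\pi_1(F\cap Z_{\reg})$. Let $\Pi/N_k$ be its image in the Galois group of the Galois closure of $f^k$. This group has order at least $e^k$, and it acts faithfully on a rationally connected covering of $F$. By the Jordan property (\cite{PS}, \cite{Bi21}) it has an abelian subgroup of index at most $J$, where $J$ depends only on $\dim F$.

Let $\Pi_0$ be the intersection of the subgroups of $\Pi$ of index at most $J$. The decreasing sequence $\Pi_0N_k$ stabilizes at a subgroup $\Pi_1$. The groups $\Pi_1/N_k$ are abelian of unbounded order, so $\Pi_1$ has positive first Betti number.

The corresponding covering $F_1$ of $F$ is rationally connected. The group $\Pi_1$ is the fundamental group of a smooth open subset of $F_1$ whose complement has codimension at least two. Such a subset has the same first Betti number as a resolution, because exceptional divisors are independent in cohomology. This number is zero, a contradiction. Hence $Z=A$.
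\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce}]
We use induction on the dimension. An abelian variety is regular over itself, so by Proposition~\ref{etale} we may assume $R\ne0$. By Propositions~\ref{model}, \ref{klt} and \ref{regular} and by (F4), $X$ is regular over the base $Y$ of an equivariant fibration with $\dim Y<\dim X$. By induction there is an admissible $Y'\dashrightarrow Y$ which is regular over an abelian variety $A$.

Let $X'$ be the normalization of $X$ in $\CC(X)\CC(Y')$. Let $E$ be a non-special vertical divisor of multiplicity $\mu$ over $D\subset Y$. Let $e$ be a ramification index of $Y'$ over $D$; it divides $\mu m_E$. By Abhyankar's lemma the ramification index of $X'$ over $E$ is $e/\gcd(e,\mu)$, which divides $m_E$. So $X'\to X$ is admissible. The same formula shows that $X'\dashrightarrow Y'$ induces on $Y'$ its given multiplicities. We conclude by Lemmas~\ref{cover} and \ref{glue}.
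\end{proof}

\begin{corollary}\label{cor}
A system $X$ has a quasi-\'etale Galois covering $V_0$ to which all surjective endomorphisms of $X$ lift, and which is regular over $\Alb V_0$ for a lift of an iterate of $f$, with $\Delta=0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{reduce} with $\Delta=0$. By Lemmas~\ref{lift} and \ref{cover} we may assume that $X'\to X$ is finite and Galois, and ramified only along special divisors. Then $X'$ is also regular over $A=\Alb X'$.

Special divisors are horizontal over $A$ by Lemma~\ref{special}. So their inertia groups act trivially on $\CC(A)$. The normalization of $X$ in the stable field $\CC(X)\CC(A)$ is therefore quasi-\'etale over $X$. It is regular over $A$ by Lemma~\ref{cover}. Dominate it as in Lemma~\ref{lift} with $U=X_{\reg}$, and apply Lemma~\ref{cover} again.
\end{proof}

\section{The case of a regular fibration}

In this section $\varpi\colon Z\to A$ is an equivariant fibration of systems onto an abelian variety. We assume that $\varpi$ is a morphism and that $Z$ is regular over $A$ with $\Delta=0$. Let $g$ be the endomorphism of $A$, and take a fixed point of $g$ as the origin.

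\begin{proposition}\label{trivial}
The morphism $\varpi$ is analytically locally trivial, and its fiber $F$ is of Fano type.
\end{proposition}

\begin{proof}
Let $\partial$ be an invariant vector field on $A$. Lift it to a rational vector field $\xi$ on $Z$, and choose $k$ and $b$ for the polar divisor of $\xi$, as in Remark~\ref{large}. Then
\[u\longmapsto\Tr_k\bigl(b\cdot\xi(f^{k*}u)\bigr)\]
is a derivation of $\CC(Z)$. It has no horizontal poles by \eqref{trace}. Since $\Tr_k(b)=1$, it lifts $dg^k(\partial)$. Thus $\varpi_*T_Z\to T_A$ is generically surjective.

Now let $\xi$ be a regular lift of $\partial$ over a small analytic neighborhood of $a\in A$. The same formula, with $b$ constant and the trace taken over this neighborhood, gives a regular lift of $dg(\partial)$ near $g(a)$. So the locus where surjectivity fails contains its inverse image under $g$. It is empty by (F3). The flows of the lifts trivialize $\varpi$, and Lemma~\ref{FT} applies.
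\end{proof}

\begin{theorem}\label{torus}
After base change by a multiplication map of $A$, we have $Z\simeq P\times^TF$ for a torus $T$ acting on $F$ and a $T$-torsor $P\to A$.
\end{theorem}

We prepare two lemmas on vector bundles. A bundle is \emph{unipotent} if it is a successive extension of copies of $\SO_A$. Let $p\colon\widetilde A\to A$ be the universal vector extension, and $\VV$ its kernel. Recall that $p_*\SO_{\widetilde A}$ is an increasing union of unipotent bundles, that $H^0(\widetilde A,\SO)=\CC$, and that $H^1(\widetilde A,\SO)=0$ (\cite{La}). Thus unipotent bundles become trivial on $\widetilde A$. By descent they correspond to algebraic representations of $\VV$.

\begin{lemma}\label{FM}
Let $E$ be a vector bundle on $A$, let $e\in H^1(A,E)$, and let $\SL$ be an ample line bundle. Suppose that $s\cdot g^{k*}e=0$ in $H^1(g^{k*}E\otimes\SL)$ for all $k\ge1$ and all $s\in H^0(\SL)$. Then $p^*e=0$.
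\end{lemma}

\begin{proof}
Put $n=\dim A$. Let $\Psi$ denote the Fourier--Mukai transform \cite{Mu}, in either direction. There is a bundle $\mathcal M$ on the dual variety with $\Psi(\mathcal M)=\SL^{-1}$. Its pullback by a multiplication map is a sum of ample line bundles. For the dual isogeny $\hat g$ we have $\Psi(\hat g^{k*}\mathcal M)=g^k_*\SL^{-1}$. Since $\hat g$ is int-amplified, Fujita's vanishing theorem gives
\[H^i(A,G\otimes g^k_*\SL^{-1})=H^0\bigl(R^i\Psi(G)\otimes\hat g^{k*}\mathcal M\bigr)\]
for a fixed bundle $G$ and $k\gg0$.

The class $e$ induces a map $R^{n-1}\Psi(E^\vee)\to R^n\Psi(\SO_A)$, whose target is the residue field at the origin. Suppose that this map is surjective. By the same vanishing, so is
\[H^{n-1}(E^\vee\otimes g^k_*\SL^{-1})\longrightarrow H^n(g^k_*\SL^{-1})\]
for $k\gg0$. But the Serre dual of this map is $s\mapsto s\cdot g^{k*}e$, which is zero. Hence the map of sheaves is zero.

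Let $U_m$ be the transform of the $m$-th infinitesimal neighborhood of the origin. It is unipotent and surjects onto $\SO_A$. By the theorem on formal functions and the Mittag-Leffler condition, the composite
\[H^{n-1}(E^\vee\otimes U_m)\longrightarrow H^{n-1}(E^\vee)\xrightarrow{\ e\ }H^n(\SO_A)\]
vanishes for large $m$. Dually, $e$ vanishes in $H^1(E\otimes U_m^\vee)$. The inclusion $\SO_A\to U_m^\vee$ splits on $\widetilde A$, so $p^*e=0$.
\end{proof}

A \emph{$\nabla$-bundle} is a vector bundle $E$ on $A$ together with an algebraic connection on $p^*E$, not necessarily flat. Coherent sheaves with connection are locally free, so the $\nabla$-bundles form an abelian tensor category. The \emph{weights} of $E$ are the classes $c_1/\rk\in\NS(A)_\QQ$ of its simple subquotients. For a rational ample class $h$, let $\mu_h$ denote the slope.

\begin{lemma}\label{nabla}
Let $E$ be a $\nabla$-bundle.
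\begin{enumerate}
\item The Harder--Narasimhan filtration of $E$ for $h$ consists of subobjects. All weights of its graded piece of slope $\mu$ have slope $\mu$. Consequently this filtration is exact on the category of $\nabla$-bundles.
\item If $E$ has only one weight and this weight is integral, then $E$ is a direct sum of bundles $L\otimes U$ with $L$ invertible and $U$ unipotent.
\end{enumerate}
\end{lemma}

\begin{proof}
The description of $p_*\SO_{\widetilde A}$ shows that $\operatorname{Hom}(p^*E',p^*E'')=0$ if all slopes of $E'$ exceed all slopes of $E''$. So the connection preserves the filtration.

Assume that $E$ is semistable, and put $\mathcal A=\End(p^*E)$. A finite-dimensional $\VV$-stable subspace of $\mathcal A$ gives a map $U\to\mathcal End(E)$ from a unipotent bundle, injective on global sections. The kernel is saturated of slope zero. If it were non-zero, its first non-zero intersection with a unipotent flag of $U$ would be $\SO_A$. Hence the map is injective, and $\mathcal A$ is finite-dimensional.

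The group $\VV$ acts on $\mathcal A$ by automorphisms. The covariant derivatives $\nabla_i$ along a basis of invariant vector fields act on it by derivations. Both preserve the radical and the simple factors of the semisimple quotient. Filter $p^*E$ by the powers of the radical, and decompose the graded pieces according to these factors. We obtain $\nabla$-bundles $E'$ on each of which $\mathcal A$ acts through a matrix algebra. The steps of the filtration are images of maps $E\otimes U\to E$. So each $E'$ is semistable of the same slope as $E$.

On the matrix algebra, $\nabla_i=\ad M_i$ for matrices $M_i$. The components of the curvature lie in $\mathcal A$. On $E'$ they are therefore $[M_i,M_j]+r_{ij}$, with scalars $r_{ij}$. Write $M$ and $r$ for the corresponding forms. Since $\operatorname{tr}M^2=\operatorname{tr}M^4=0$ and $p$ is a homotopy equivalence, we have $c_1(E')/\rk E'=[r]$ and $c_2(\mathcal End\,E')=0$.

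Let $\mathfrak m$ be the Lie algebra generated by the $M_i$. A subobject $E''\subset E'$ is stable under the curvature and its covariant derivatives, hence under $[\mathfrak m,\mathfrak m]$. At any point, $\det E''$ is an eigenline of this ideal in an exterior power of the fiber of $E'$. By Lie's lemma the corresponding eigenspace is $\mathfrak m$-stable. Taking traces on it shows that the eigenvalue of $[M_i,M_j]$ is zero. Hence $c_1(E'')/\rk E''=[r]$. This proves (1).

If $E$ is simple, then $E=E'$. So in (2), a twist of $E$ by a line bundle is semistable with $c_1=c_2=0$. By \cite{Si}, Theorem~2, it is a successive extension of irreducible unitary flat bundles. These are line bundles, and there are no extensions between distinct elements of $\Pic^0(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus}]
We may assume $\dim A>0$ and $\dim F>0$. Choose a finitely generated, torsion free, $f^*$-stable subgroup $M\subset\Pic(Z)$ containing an ample class. Put
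\[\SA=\bigoplus_{D\in M}\varpi_*\SO_Z(D).\]
Since $H^1(F,\SO_F)=0$, this is an analytically locally trivial bundle of $M$-graded algebras. Its fiber $S$ is a finitely generated domain by \cite{BCHM}. So $\SA$ is associated with a torsor $\mathcal P$ under the linear algebraic group $G$ of graded automorphisms of $S$. Let $\SW\subset\SA$ be a finite sum of graded pieces which generates $\SA$.

The iterate $f^k$ gives a finite injective homomorphism $\varphi\colon g^{k*}\SA\to\SA$, which maps degree $D$ to degree $f^{k*}D$. The normalized trace $t\colon\SA\to g^{k*}\SA$ is a retraction of $\varphi$.

\smallskip
\emph{Step}~1. \emph{The torsor $p^*\mathcal P$ has a connection.}

Consider the Atiyah sequence
\[0\to\ad\mathcal P\to\operatorname{At}\mathcal P\to T_A\to0.\]
The sections of the middle term are the derivations of $\SA$ of degree zero. The rule $\xi\mapsto t\circ\xi\circ\varphi$ is an $\SO_A$-linear map from this sequence to its pullback by $g^k$, and it induces $dg^k$ on $T_A$. Choose an ample $\SL$ with $H^1(\ad\mathcal P\otimes\SL)=0$. Every section of $T_A\otimes\SL$ then lifts to $g^{k*}\operatorname{At}\mathcal P\otimes\SL$. So Lemma~\ref{FM} applies to each component of the extension class, and the sequence splits on $\widetilde A$.

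\smallskip
\emph{Step}~2. \emph{Degeneration to the graded algebra.}

Every representation of $G$ now gives a $\nabla$-bundle. By Lemma~\ref{nabla}(1), the Harder--Narasimhan filtrations form an exact filtration of the fiber functor, compatible with tensor products. Such a filtration comes from a rational cocharacter of $G$ (\cite{Sa}, IV.2.4). By parallel transport there are local isomorphisms of filtered algebras $\gr\SA\to\SA$ inducing the identity on $\gr\SA$. We call them \emph{splittings}. Since $g$ lifts to $\widetilde A$, the same holds for $\SA'=g^{k*}\SA$ and its generators $\SW'=g^{k*}\SW$.

After a base change the weights of $\SW$ are integral. After another, the line bundles which occur in its simple subquotients, as in Lemma~\ref{nabla}(2), generate a torsion free group $\Gamma\subset\Pic(A)$.

Let $\Xi$ be the finite set of non-zero differences of weights of $\SW$. Fix a compact neighborhood of an ample class inside the ample cone. Let $C$ bound $|\mu_h(\chi)|$ for $h$ in this neighborhood and $\chi\in\Xi$. The classes $g^{k*}\chi$ tend to infinity. Pass to a subsequence along which their directions converge. A general rational $h$ in the neighborhood then satisfies
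\begin{equation}\label{gap}
0<|\mu_h(\chi)|\le C<|\mu_h(g^{k*}\chi)|\qquad(\chi\in\Xi)
\end{equation}
for infinitely many $k$. We filter $\SA$ and $\SA'$ by slopes for this $h$, and take such a $k$ large.

Each graded piece of $\SW$ has only one weight, and $\gr\SW$ generates $\gr\SA$. Hence
\[\gr\SA=\bigoplus_{L\in\Gamma}L\otimes\mathcal U_L,\]
where $\mathcal U=\bigoplus\mathcal U_L$ is an algebra which is a direct sum of unipotent bundles. There is a similar algebra $\mathcal U'$ for $\gr\SA'$.

The maps $\varphi$ and $t$ preserve the filtrations. Thus $\varphi_0=\gr\varphi$ is injective. The coefficients of the characteristic polynomial of a local section $x$ of $\SA$ are universal polynomials in the $t(x^i)$. So the characteristic equation passes to the graded algebras. A homogeneous $x\in\gr\SA$ of degree $D\in M$ therefore satisfies
\begin{equation}\label{integral}
x^N+\varphi_0(a_1)x^{N-1}+\dots+\varphi_0(a_N)=0,\qquad\deg a_i=i\,(f^*)^{-k}D.
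\end{equation}

\smallskip
\emph{Step}~3. \emph{The algebras $\mathcal U$ and $\mathcal U'$ are constant.}

They correspond to actions of $\VV$ on their fibers, and $\varphi_0$ induces an equivariant injection of these fibers. For an element $x$ of a fiber, let $\ell(x)$ be the degree of the polynomial map $v\mapsto v\cdot x$ on $\VV$. The fibers are domains, so $\ell(xy)=\ell(x)+\ell(y)$.

Write $|D|$ for the degree of $D|_F$ with respect to a fixed ample divisor. On the generators of $\mathcal U'$ we have $\ell\le\rk\SW$. Those with $|D|=0$ lie in one-dimensional graded pieces, and have $\ell=0$. Hence $\ell(a)\le\rk\SW\cdot|\deg a|$ on $\mathcal U'$. By \eqref{integral}, a homogeneous generator $x$ of $\mathcal U$ of degree $D$ satisfies
\[\ell(x)\le\max_i\ell(a_i)/i\le\rk\SW\cdot|(f^*)^{-k}D|.\]
This is less than one for large $k$, by (F1). So $\VV$ acts trivially for $\mathcal U$, and hence for $\mathcal U'$.

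Thus $\gr\SA$ is associated with the torsor $P=\operatorname{Spec}_A\bigoplus_{L\in\Gamma}L$ under the torus $T$ with character group $\Gamma$. Likewise $\gr\SA'$ is associated with a torus torsor.

\smallskip
\emph{Step}~4. \emph{We have $\SA\simeq\gr\SA$.}

Choose splittings $s_\alpha$ of $\SA$ and $s'_\alpha$ of $\SA'$ on a Stein covering of $A$. Suppose that the maps $s_\alpha^{-1}s_\beta-1$ raise slopes by at least $j>0$. Their components of slope $j$ form a cocycle $(e_{\alpha\beta})$. It takes values in the bundle $\mathfrak u_j$ of $\SO_A$-linear derivations of $\gr\SA$ which preserve the $M$-degree and raise slopes by $j$. A derivation is determined by its action on $\gr\SW$. So $\mathfrak u_j\ne0$ for only finitely many $j$, and these satisfy $j\le C$.

By \eqref{gap}, the maps $s_\alpha'^{-1}s'_\beta-1$ raise slopes by more than $C$. Let $\varphi_{\alpha,j}$ be the component of $s_\alpha^{-1}\varphi s'_\alpha$ raising slopes by $j$. For $j\le C$ we obtain
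\[\varphi_{\alpha,j}-\varphi_{\beta,j}=e_{\alpha\beta}\circ\varphi_0.\]
Thus the cocycle becomes a coboundary under the map
\[\mathfrak u_j\longrightarrow\mathcal Hom(\gr\SW',\gr\SA)_j,\qquad\xi\longmapsto\xi\circ\varphi_0.\]
This map is injective, since a derivation of a domain of characteristic zero vanishes if it kills a subring over which the domain is integral. By Step~3, both sides are direct sums of line bundles of slope $j$. So the map is split injective, and $(e_{\alpha\beta})$ is a coboundary.

We may therefore correct the $s_\alpha$ by exponentials of sections of $\mathfrak u_j$ and increase $j$. After finitely many steps the $s_\alpha$ glue. The resulting isomorphism is algebraic by GAGA. Taking Proj of the subalgebra given by an ample class of $M$, we get $Z\simeq P\times^TF$.
\end{proof}

\section{The proof of Theorems~\ref{main} and \ref{second}}

\begin{proof}[Proof of Theorem~\ref{main}]
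Let $V_0$ be as in Corollary~\ref{cor}, and let $Z_0\to A_0$ be the graph of its Albanese map. All surjective endomorphisms of $V_0$ lift to $Z_0$. By Proposition~\ref{trivial} and (F5), the group $\pi_1((Z_0)_{\reg})$ is an extension of $\pi_1(A_0)$ by a finite group. So it is virtually free abelian. For large $N$, the intersection $\Pi$ of its subgroups of index at most $N$ embeds in $\pi_1(A_0)$.

The covering of $Z_0$ given by $\Pi$ is a bundle over an \'etale covering of $A_0$, and its fiber has simply connected smooth locus. It is regular over its base by Lemmas~\ref{lift} and \ref{cover}. By Proposition~\ref{trivial} and Theorem~\ref{torus}, the covering $Z\to Z_0$ given by $m\Pi$ satisfies (2) and (3) for some $m$.

The subgroup $m\Pi$ is preserved by all endomorphisms of $\pi_1((Z_0)_{\reg})$. So all surjective endomorphisms of $Z_0$ lift to $Z$, including those coming from the Galois group of $V_0/X$. Let $Z\to V\to V_0$ be the Stein factorization. Then $V\to X$ is quasi-\'etale and Galois. Since $F$ is rationally connected, $A$ is the Albanese variety of $V$. The map $Z\to V\times A$ is finite, so $Z$ is the graph. Together with (F1), this proves (4).

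Finally, every quasi-\'etale covering of $X$ is dominated by an equivariant quasi-\'etale covering of $V$. The latter is regular over $A$ by Lemma~\ref{cover}. By Lemma~\ref{FT}, the components of its general fibers over $A$ are rationally connected. So its irregularity is $\dim A$, by (F2). Hence $q^\natural(X)=\dim A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
(1) If $q^\natural(X)=0$, then $V=F$. So its quasi-\'etale quotient $X$ is of Fano type. This implies that $\pi_1(X_{\reg})$ is finite, by (F5), and finiteness implies $q^\natural(X)=0$.

(3) Here $F=\PP^1$, and $T$ has two fixed points on it.

(2) Every line bundle on $Z$ has the form $(P\times^T\mathcal H)\otimes\varpi^*L$ for a $T$-linearized line bundle $\mathcal H$ on $F$. The sections of its $m$-th power form the space
\[\bigoplus_\chi H^0(F,\mathcal H^m)_\chi\otimes H^0(A,L_\chi\otimes L^m),\]
where $L_\chi$ is the line bundle attached to the character $\chi$. An effective line bundle on $A$ is semi-ample. So stable base loci on $Z$ are subbundles. Take the line bundle to be $N=\rho^*H$, with $H$ ample on $V$. The exceptional locus of $\rho$ is the augmented base locus of $N$. Hence it equals $P\times^TF_0$ for a $T$-stable closed subset $F_0\subset F$.

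Let $E$ be a divisorial component of $F_0$. We claim that some one-parameter subgroup of $T$ acts trivially on $E$ but not on $F$. The bundle $\mathcal H$ is ample, because $Z\to V\times A$ is finite. Let $Q$ be its weight polytope. The class $L_\chi+L$ is nef for all $\chi\in Q$, since $N$ is nef on the sections given by the $T$-fixed points. It is ample for some $\chi\in Q$, since $N$ is big. Hence it is ample on the relative interior of $Q$. As $N$ is not big on $P\times^TE$, the weight polytope of $E$ misses this interior. So it lies in a proper face of $Q$, which proves the claim.

Put $F^\circ=F_{\reg}\setminus F_0$. The image of $\pi_1(T)$ in $\pi_1(F^\circ)$ is central. By the claim it contains the $m$-th power of a small loop around each such $E$, for some $m>0$. The divisors $P\times^TE$ are special. Give all special divisors the multiplicity $m$. Lemma~\ref{FT} and (F5) then show that the image of $\pi_1(T)$ has finite index.

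So for $x\in F^\circ$, the map $P\to P\times^TF^\circ$ given by $x$ has image of finite index on fundamental groups. The group $\pi_1(P)$ is a central extension of $\pi_1(A)$ by $\pi_1(T)$. Since $P\times^TF^\circ$ is a dense open subset of $V_{\reg}$, the assertion follows.
\end{proof}

\begin{example}\label{ex}
Let $E$ be an elliptic curve and $\SL$ the Poincar\'e bundle on $E\times E$. The involution $1\times(-1)$ lifts to an involution $\iota$ of $\PP(\SO\oplus\SL)$ which exchanges the two sections. The polarized endomorphism given by $[2]^*\SL\simeq\SL^4$ commutes with $\iota$, so it descends to the quotient $X$. The first projection $X\to E$ is flat with normal rational fibers, and it satisfies the conclusion of Theorem~1.1 of \cite{NZ}. It is not locally trivial. Indeed, the fiber over $a$ determines its irregular quasi-\'etale double covering $\PP_E(\SO\oplus\SL_a)$, and these surfaces vary with $a$.
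\end{example}

\begin{example}
The bound on the nilpotency class in Theorem~\ref{second}(2) is sharp. Let $L$ be a symmetric very ample line bundle on an elliptic curve $E$, with section ring $S$. Multiplication by $2$ induces a polarized endomorphism of $X=\operatorname{Proj}(S\otimes S)$. The smooth locus of $X$ is the $\CC^*$-bundle of $L\boxtimes L^{-1}$ over $E\times E$. Its fundamental group is a Heisenberg group, which is not virtually abelian.
\end{example}

\end{document}
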